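\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\1{\mathbf{1}}
\newcommand\B{\mathcal{B}}
\newcommand\X{\mathcal{X}}
\newcommand\eps{\varepsilon}
\newcommand\les{\lesssim}
\newcommand\ges{\gtrsim}
\newcommand\EGL{E_{\mathrm{GL}}}
\newcommand\wE{\widetilde{E}}
\newcommand\bext{b_{\mathrm{ext}}}
\newcommand\Per{\operatorname{Per}}
\newcommand\supp{\operatorname{supp}}
\newcommand\Div{\operatorname{div}}
\newcommand\dist{\operatorname{dist}}
\newcommand\av[1]{\left\langle #1\right\rangle}
\newcommand\step[1]{\smallskip\noindent{\it Step #1.}}

\begin{document}
\title{Self-similar ground states of the Ginzburg-Landau functional near the critical field}
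\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We identify the ground-state pattern of a thick type-I superconducting plate in a perpendicular field slightly below the critical one. We work with the three-dimensional Ginzburg-Landau model and any $\kappa<1/\sqrt2$. Asymptotically, the superconducting phase consists of round needles which do not split. One family of needles crosses the plate. All the others are attached to the surface and are dilates of a single profile, and their lengths are given by a renewal equation. Close to the surface the pattern becomes invariant under a continuous group of dilations. The proof reduces the problem to a convex one for measures on needle profiles, which we solve exactly.
\end{abstract}

\section{Introduction}

A wide plate made of a type-I superconductor cannot expel a perpendicular magnetic field. It decomposes into normal and superconducting domains, and this mixture is called the intermediate state. L.~Landau realized that in a thick plate the domains should be coarse in the bulk, to save interfacial energy, and fine at the surface, where the flux has to become uniform \cite{Landau}. He proposed that they refine by repeated splitting, and self-similar splitting has guided the constructions in this subject ever since. It is a different question whether ground states really are self-similar, and what they look like. We answer it for applied fields close to the critical one.

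The sample is $Q_{L,T}:=Q_L\times(-T,T)$, where $Q_L$ is a square of side $L$ with periodic boundary conditions. For an order parameter $u$ and a magnetic potential $A$, the Ginzburg-Landau energy is
\begin{equation}\label{GL}
\EGL(u,A):=\int_{Q_{L,T}}|\nabla_Au|^2+\frac{\kappa^2}{2}(1-|u|^2)^2dx+\int_{Q_L\times\R}|\nabla\times A-\bext e_3|^2dx,
\end{equation}
where $\nabla_Au:=\nabla u-iAu$. Type-I materials are those with $\kappa<1/\sqrt2$. The thermodynamic critical field is $h:=\kappa/\sqrt2$, and a planar wall between the two phases has energy $h^2\sigma$ per unit area, with $\sigma=\sigma(\kappa)>0$ given by \eqref{sigma}.

For a sharp-interface version of \eqref{GL}, the scaling of the minimal energy was determined for all applied fields by Choksi, Conti, Kohn and Otto \cite{CKO,CCKO}. The weak-field scaling laws were extended to \eqref{GL} in \cite{COS}. Conti, Goldman, Otto and Serfaty \cite{CGOS} then showed that in weak fields, and for $\kappa\to0$, the energy $\Gamma$-converges to a branched transport functional. Local scaling laws for minimizers of such functionals have been studied in \cite{DGR,CGO,LY}, but the minimizers themselves have not been identified. Self-similarity is known in two dimensions, by the work of Conti \cite{Conti} on the Kohn-M\"uller model \cite{KM} and of Goldman \cite{Gol} on a planar transport model. We are not aware of a published result of this kind in three dimensions.

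We consider the opposite end of the phase diagram to that of \cite{CGOS}. Let
\[
\bext=(1-\theta)h,\qquad 0<\theta\ll1,\qquad \Lambda:=\log(1/\theta).
\]
The superconducting phase is then the minority phase, with volume fraction $\theta$. Suppose that it consists of slender vertical needles. Around a needle of radius $r(x_3)$, conservation of flux forces a horizontal field which decays like the inverse of the distance to the axis. The needle therefore costs approximately
\begin{equation}\label{heur}
h^2\int 2\pi\sigma r+\frac{\Lambda}{4\pi}\big(\partial_3(\pi r^2)\big)^2\,dx_3 .
\end{equation}
Balancing the two terms gives the typical radius $r_0$, the spacing $d$ and the energy $h^2\tau$ per unit of superconducting volume:
\begin{equation}\label{scales}
r_0:=2\Big(\frac{\sigma T^2}{\Lambda}\Big)^{1/3},\qquad d:=\frac{r_0}{\sqrt\theta},\qquad \tau:=\frac{2\sigma}{r_0}=\frac{\Lambda r_0^2}{4T^2}.
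\end{equation}
We fix $\kappa$ and consider sequences of parameters with
\begin{equation}\label{regime}
\theta\to0,\qquad \gamma:=\theta/\tau\to+\infty,\qquad L\ge T .
\end{equation}
This is the near-critical branching regime of \cite{CCKO}. It covers the limit $T\to+\infty$ followed by $\theta\to0$, and it implies $1\ll r_0\ll d\ll T$. After subtracting the bulk energy we are left with
\[
\wE(u,A):=\frac{\EGL(u,A)-2TL^2h^2(1-\theta^2)}{2TL^2h^2\theta\tau}.
\]

We observe a configuration through vertical cylinders. By symmetry it suffices to describe the upper half of the plate. Let $t\in(0,1)$ be the rescaled depth and let $\B'(y,R)$ be the horizontal disk of center $y$ and radius $R$. We set
\[
a_{y,R}(t):=\frac1{\pi r_0^2}\int_{\B'(y,R)}|u|^2\big(x',T(1-t)\big)\,dx'.
\]
We average over all cylinders which are much wider than a needle and much narrower than the spacing. Precisely, let $R_-:=\Lambda r_0$, $R_+:=d/\Lambda$, $\Lambda_1:=\log(R_+/R_-)$ and
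\[
\av{G}:=\frac{d^2}{L^2\Lambda_1}\int_{R_-}^{R_+}\int_{Q_L}G(y,R)\,\frac{dy\,dR}{R^3}.
\]
For well-separated needles, $\av{\Phi(a_{y,R})}$ is approximately the sum of $\Phi$ over the profiles of the needles, per horizontal area $\pi d^2$.

We next describe the limiting pattern. Let $c$ be the best constant in the Hardy-type inequality
\begin{equation}\label{Hardy}
c\int_0^\infty t^{-2/3}a\,dt\le\int_0^\infty\sqrt a+\dot a^2\,dt\qquad\text{for }a\ge0,\ a(0)=0 .
\end{equation}
We show in Section \ref{sec:limit} that the extremals are the dilates
\[
\alpha_\lambda(t):=\lambda^{4/3}\alpha(t/\lambda),\qquad\lambda>0,
\]
of one function $\alpha$. It is positive on $(0,1)$, vanishes on $[1,\infty)$ and has a unique maximum point $t_m$. Set
\begin{equation}\label{constants}
z_0:=t_m^{-4/3}\alpha(t_m),\qquad t_*:=\frac5{6c\sqrt{z_0}-1},\qquad a_0:=z_0t_*^{4/3},\qquad C_*:=\frac3{\sqrt{a_0}}.
\end{equation}
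It turns out that $1/2\le t_*<1$. The \emph{trunk} is the profile $\bar\alpha(t):=\alpha_{t_*/t_m}(\min\{t,t_*\})$. It follows a dilate of $\alpha$ up to its maximal value $a_0$ and is cylindrical from there on. Finally, there is exactly one positive measure $N$ on $(0,t_*]$ which solves the renewal equation
\begin{equation}\label{renewal}
\frac{\bar\alpha(t)}{a_0}+\int\alpha_\lambda(t)\,dN(\lambda)=1\qquad\text{for }t\in(0,1).
\end{equation}
This measure has no atoms and charges every subinterval of $(0,t_*]$. Our main result is the following.

\begin{theorem}\label{main}
Let $\kappa\in(0,1/\sqrt2)$ and let $(T_n,L_n,\theta_n)$ satisfy \eqref{regime}. Then $\inf\wE\to C_*$. Let $(u_n,A_n)$ be any sequence of admissible pairs with $\wE(u_n,A_n)\to C_*$, and let $\Phi:L^1(0,1)\to\R$ be Lipschitz with $\Phi(0)=0$. Then the following holds.
\begin{enumerate}
\item[(i)] (Round needles.) With the infimum taken over all disks $D\subset\R^2$,
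\[
\lim_{n\to+\infty}\av{\int_0^1\inf_D\frac1{\pi r_0^2}\int_{\B'(y,R)}\big||u_n|^2(x',T_n(1-t))-\1_D(x')\big|\,dx'dt}=0 .
\]
\item[(ii)] (The pattern.) Along the whole sequence,
\[
\lim_{n\to+\infty}\av{\Phi(a_{y,R})}=\frac{\Phi(\bar\alpha)}{a_0}+\int\Phi(\alpha_\lambda)\,dN(\lambda).
\]
\item[(iii)] (Self-similarity.) With $c_1:=\big(\int_0^1\alpha\,dt/t\big)^{-1}$,
\[
\lim_{\eps\to0}\lim_{n\to+\infty}\eps^{4/3}\av{\Phi\big(\eps^{-4/3}a_{y,R}(\eps\,\cdot)\big)}=c_1\int_0^\infty\Phi(\alpha_\lambda)\,\frac{d\lambda}{\lambda^{7/3}} .
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Proposition \ref{upper} gives $\limsup\inf\wE\le C_*$. By Lemma \ref{reduction}, $\wE\ge\frac12(F^++F^-)$, where $F^\pm\ge0$ are energies of the two halves of the plate. Proposition \ref{lower} gives $\liminf F^\pm\ge C_*$ along every sequence. Hence $\inf\wE\to C_*$ and $F^+(u_n,A_n)\to C_*$. Assertions (i) and (ii) now follow from Proposition \ref{lower}, and (iii) follows from (ii) and \eqref{blowup}.
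\end{proof}

The refinement therefore does not take place by splitting. Towards the surface each needle tapers off, and new needles appear at every depth below $t_*T$. Apart from the trunks, all needles are exact dilates of each other in the limit. Since $N$ has no atoms, no pattern made of discrete generations is asymptotically optimal. In particular, this rules out dyadic constructions.

The assertions are weighted by superconducting volume. They give no information on the lateral arrangement of the needles or on small deflections of their axes, which do not affect the energy at leading order. Moreover, (iii) is an iterated limit, so we make no claim about arbitrarily small depths at fixed parameters.

The pattern arises from a convex problem. The energy \eqref{heur} of a rescaled half needle is $e(a)=\int_0^1\sqrt a+\dot a^2dt$, and the needles interact only through their total volume fraction. We are thus led to minimize $\int e\,d\nu$ among measures $\nu$ on profiles with $\int a\,d\nu=1$. Theorem \ref{limit} solves this problem. The Lagrange multiplier of the constraint is $ct^{-2/3}$ up to depth $t_*$ and constant below. The delicate points are to show that no profile has negative energy against this multiplier, and that \eqref{renewal} has a positive solution. Both rest on the fact that the dilates $\alpha_\lambda$ are ordered.

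We now comment on the passage from \eqref{GL} to this problem. Lemma \ref{reduction} bounds $\EGL$ from below, with no loss in the constant, by a Modica-Mortola energy \cite{MM} plus a stray-field energy. It adapts Bogomol'nyi's completion of squares \cite{Bog}, used in \cite{COS,CGOS}, to the one-dimensional wall of \cite{CHMO}. We then apply the isoperimetric inequality in every disk $\B'(y,R)$, and split the field energy over the same disks in the spirit of Fefferman and de la Llave \cite{FdL}. Averaging over $R$ produces the logarithm in \eqref{heur} without any assumption on the geometry of the domains. For the upper bound we superpose lattices of needles. No flux quantization is needed, because $u$ is supported in simply connected tubes.

The closest earlier work concerns ferromagnets near saturation. Kn\"upfer and Muratov \cite{KnMu} proved the scaling law in that setting, using a discretely self-similar array of needles which they proposed as a candidate for the minimizer. They also derived the analogue of \eqref{heur} formally and computed the shape of a single needle crossing the plate. For one isolated domain, a needle energy was obtained as a $\Gamma$-limit by Kn\"upfer and Stantejsky \cite{KnSt}. For \eqref{GL} at fixed $\kappa$, a sharp-interface limit was proved in two dimensions by Cosenza, Goldman and Zilio \cite{CGZ}.

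The paper is organized as follows. Section \ref{sec:not} collects notation and standard tools. Section \ref{sec:GL} studies the wall and reduces the Ginzburg-Landau functional. In Section \ref{sec:limit} we solve the limiting problem. The lower and upper bounds are proved in Sections \ref{sec:lower} and \ref{sec:upper}.

\section{Notation and preliminary results}\label{sec:not}

A prime denotes horizontal components, as in $x=(x',x_3)$, $\nabla'$ and $\Div'$. A dot denotes the derivative of a function of one variable. The constants implicit in $\les$, $\ges$ and $\sim$ may depend on $\kappa$, but not on $T$, $L$, $\theta$. We identify $Q_L$ with a torus and usually omit the index $n$. We write $\hat g(\xi):=\int_0^\infty e^{-\xi s}g(s)ds$ for the Laplace transform, and likewise for measures.

We use the following classical results.
\begin{itemize}
\item \emph{Quantitative isoperimetry} \cite{FMP}. For $E\subset\R^2$ of finite area there is a disk $D$ with $|D|=|E|$ and $|E\triangle D|^2\les|E|^{3/2}\big(\Per E-2\sqrt{\pi|E|}\big)$.
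\item \emph{Bernstein's theorem} \cite[XIII.4]{Feller}. If $\Pi>0$ on $(\xi_1,\infty)$ and $\dot\Pi$ is completely monotone there, then $1/\Pi$ is completely monotone. It is therefore the Laplace transform, on $(\xi_1,\infty)$, of a positive measure on $[0,\infty)$.
\item \emph{Wiener's theorem} \cite[Ch.~9]{Rudin}. If the Fourier transform of $\beta\in L^1(\R)$ has no zeros, $v\in L^\infty(\R)$ and $\beta*v=0$, then $v=0$.
\item \emph{Prokhorov's theorem} \cite[Th.~1.3.9]{VW}. Let $P_n$ be Borel measures of bounded mass on a separable metric space. Suppose that for each $\eps>0$ there is a compact set such that $\limsup_nP_n(U^c)\le\eps$ for all its open neighborhoods $U$. Then a subsequence converges narrowly.
\end{itemize}

\begin{lemma}\label{disks}
For every $H'\in L^2(Q_L;\R^2)$,
\[
\int_0^\infty\int_{Q_L}\big|\1_{\B'(0,R)}*\Div'H'\big|^2\,\frac{dy\,dR}{R^3}\le2\pi^2\int_{Q_L}|H'|^2dx' .
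\]
\end{lemma}
\begin{proof}
Let $J$ be the Fourier transform of the characteristic function of the unit disk. By Parseval's identity, it suffices to observe that for $k\neq0$
\[
\int_0^\infty|k|^2\,|R^2J(Rk)|^2\,\frac{dR}{R^3}=\frac1{2\pi}\int_{\R^2}|J|^2=2\pi^2.\qedhere
\]
\end{proof}

\section{The Ginzburg-Landau functional}\label{sec:GL}

A pair $(u,A)$ is admissible if $u\in H^1_{\rm loc}(\R^2\times[-T,T];\mathbb C)$, $A\in H^1_{\rm loc}(\R^3;\R^3)$, and the quantities
\[
f:=|u|,\qquad B:=\nabla\times A,\qquad j:=\operatorname{Im}(\bar u\nabla_Au)
\]
are $Q_L$-periodic. Recall that $|\nabla_Au|^2=|\nabla f|^2+|j|^2/f^2$ a.e., where the quotient is zero on $\{f=0\}$. If the energy is finite, then $\Div B=0$ implies that $B_3$ has average $\bext$ on every horizontal slice. Consequently
\begin{multline}\label{bulk}
\EGL(u,A)-2TL^2h^2(1-\theta^2)=\int_{Q_L\times\{|x_3|>T\}}|B-\bext e_3|^2dx\\
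+\int_{Q_{L,T}}|\nabla_Au|^2+h^2\big((1-f^2)^2-1\big)+(B_3-h)^2+|B'|^2\,dx .
\end{multline}

Chapman, Howison, McLeod and Ockendon \cite{CHMO} proved that the system
\begin{equation}\label{wall}
\ddot f_0=A_0^2f_0-2h^2f_0(1-f_0^2),\qquad\ddot A_0=f_0^2A_0\qquad\text{on }\R
\end{equation}
has a solution with $(f_0,A_0)\to(1,0)$ at $-\infty$ and $(f_0,\dot A_0)\to(0,h)$ at $+\infty$. It is unique up to translation and monotone: $0<f_0<1$, $\dot f_0<0$, $A_0>0$ and $B_0:=\dot A_0>0$. The second derivatives are bounded near $-\infty$, so the first derivatives tend to zero there. The first integral of \eqref{wall} then reads
\begin{equation}\label{firstint}
\dot f_0^2-f_0^2A_0^2=h^2(1-f_0^2)^2-B_0^2=:W_0 .
\end{equation}
We define
\begin{equation}\label{sigma}
\sigma:=\frac2{h^2}\int_\R W_0\,dx .
\end{equation}

\begin{lemma}\label{walllemma}
Let $h<1/2$. Then $W_0>0$, the ratio $W_0/f_0^2$ has a positive limit at $+\infty$, and $0<\sigma<\infty$. For every $\eps>0$ there are $\xi_0\ge1$ and smooth functions $f_*,A_*$, equal to $1,0$ for $x\le-\xi_0$ and to $0,hx$ for $x\ge\xi_0$, such that
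\begin{equation}\label{cutwall}
\int_\R\dot f_*^2+f_*^2A_*^2+h^2\big((1-f_*^2)^2-1\big)+(\dot A_*-h)^2dx\le h^2(\sigma+\eps).
\end{equation}
\end{lemma}
\begin{proof}
Let $X:=-\dot f_0-f_0A_0$ and $Y:=h(1-f_0^2)-B_0$. By \eqref{firstint}, both have the sign of $W_0$, and $X^2\le|W_0|\to0$ at $+\infty$. From \eqref{wall},
\[
\dot X=A_0X+f_0Y-h(1-2h)f_0(1-f_0^2).
\]
Thus $\dot X<0$ wherever $X\le0$. If $X\le0$ at some point, then $X$ decreases from there on and cannot tend to zero. Hence $X$, $Y$ and $W_0$ are positive.

Since $|\dot f_0|>f_0A_0$ and $A_0\to+\infty$, the function $f_0$ decays faster than any exponential at $+\infty$. Moreover $h-B_0=\int_x^\infty f_0^2A_0\le f_0^2/2$, so that $W_0\le2h(h-B_0)\le hf_0^2$. By \eqref{firstint} we get $f_0A_0/|\dot f_0|\to1$, and l'H\^opital's rule gives $(h-B_0)/f_0^2\to1/2$. Therefore $W_0/f_0^2\to h(1-2h)>0$. As $\dot f_0$ is bounded and integrable and $W_0\le\dot f_0^2$, the constant $\sigma$ is finite.

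After a translation, $A_0-hx\to0$ at $+\infty$. For $(f_0,A_0)$ the integrand in \eqref{cutwall} equals $2W_0+2\frac{d}{dx}\big(A_0(B_0-h)\big)$. Its integral over $(-\xi_0,\xi_0)$ thus tends to $h^2\sigma$ as $\xi_0\to+\infty$. Interpolating to the limiting states on the first and last unit interval has a cost which tends to zero.
\end{proof}

We use $f_0$ as a coordinate across the wall. Define $\chi:[0,\infty)\to[0,1]$ by $\chi(f_0):=1-B_0/h$, $\chi(0):=0$ and $\chi:=1$ on $[1,\infty)$. Let
\[
W(s):=(1-s^2)^2-(1-\chi(s))^2,\qquad\omega(s):=1-\big(h\dot\chi(s)/s\big)^2 .
\]
Then $h^2W(f_0)=W_0$ and $\omega(f_0)=W_0/\dot f_0^2$. By Lemma \ref{walllemma}, $\chi$ is Lipschitz, $0<\omega\le1$, $W>0$ outside $\{0,1\}$, and $\chi(s)\les s^2\les W(s)$ for small $s$. Furthermore,
\begin{equation}\label{MMconst}
\int_0^12h\sqrt{\omega W}\,ds=h^2\sigma .
\end{equation}

Given an admissible pair, we extend $\chi(f)$ by zero outside the sample and set
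\[
m(x_3):=\frac1{\theta L^2}\int_{Q_L}\chi(f)\,dx',\qquad H:=B-\bext e_3+h\big(\chi(f)-\theta m\big)e_3 .
\]
The energy of the upper half of the plate is
\begin{multline*}
F^+(u,A):=\frac1{TL^2h^2\theta\tau}\Big[\int_{Q_L\times(0,T)}\omega(f)|\nabla'f|^2+h^2W(f)\,dx+\int_{Q_L\times(0,\infty)}|H|^2dx\Big]\\
+\frac\gamma T\int_0^T(m-1)^2dx_3,
\end{multline*}
and $F^-$ is defined symmetrically.

\begin{lemma}\label{reduction}
Every admissible pair of finite energy satisfies $\wE\ge\frac12(F^++F^-)$.
\end{lemma}
\begin{proof}
Let $w\in C^1([0,\infty))$ with $w(0)=0$ and $\dot w\in C_c((0,1))$. On almost every horizontal slice we have, in the sense of distributions,
\[
\nabla'\times\Big(w(f)\frac{j'}{f^2}\Big)=\dot w(f)\,\nabla'f\times\frac{j'}{f^2}-w(f)B_3 .
\]
For smooth pairs this follows from $j/f^2=\nabla\arg u-A$. It extends to the general case because every term is continuous under $H^1_{\rm loc}(\R^2)$ convergence. The field on the left is periodic. Integrating and using Young's inequality, we find
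\[
2\int_{Q_L}w(f)B_3\,dx'\le\int_{Q_L}\frac{|j'|^2}{f^2}+\frac{\dot w(f)^2}{f^2}|\nabla'f|^2dx'.
\]
We take $\dot w=\zeta_kh\dot\chi$ with cutoff functions $\zeta_k\uparrow1$ on $(0,1)$, and obtain in the limit
\[
\int_{Q_L}|\nabla_Au|^2dx'\ge\int_{Q_L}\omega(f)|\nabla'f|^2+2h\chi(f)B_3\,dx' .
\]
Writing $\chi$ for $\chi(f)$, we also have the pointwise identity
\[
2h\chi B_3+h^2(1-f^2)^2+(B_3-\bext)^2=h^2W(f)+(B_3-\bext+h\chi)^2+h^2(1-2\theta\chi).
\]
Since $H_3$ has average zero on each slice, the last two terms integrate over $Q_L$ to
\[
\int_{Q_L}H_3^2\,dx'+L^2h^2\big(\theta^2(m-1)^2+1-\theta^2\big).
\]
Integration in $x_3$ concludes the proof.
\end{proof}

\section{The limiting energy}\label{sec:limit}

Let $\X$ be the set of nonnegative, nonzero elements of $L^2(0,1)$, with the $L^2$ metric. We set
\[
e(a):=\int_0^1\sqrt a+\dot a^2\,dt\quad\text{if $a\in H^1(0,1)$ and $a(0)=0$,}
\]
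and $e(a):=+\infty$ otherwise. A positive Borel measure $\nu$ on $\X$ is called admissible if $\int a\,d\nu=1$ a.e.\ in $(0,1)$. Its energy is $I(\nu):=\int e\,d\nu$.

\begin{theorem}\label{limit}
The minimum of $I$ among admissible measures is $C_*$. The only minimizer is
\[
\nu_*:=\frac1{a_0}\delta_{\bar\alpha}+\int\delta_{\alpha_\lambda}\,dN(\lambda).
\]
\end{theorem}

\subsection{The self-similar needle}

\begin{lemma}\label{needle}
The constant $c$ in \eqref{Hardy} is positive. It is attained by a function $\alpha\in C^1((0,\infty))$ which is positive on $(0,1)$, vanishes on $[1,\infty)$, and satisfies $\alpha\les t$ and
\begin{equation}\label{EL}
2\ddot\alpha=\frac1{2\sqrt\alpha}-ct^{-2/3}\qquad\text{in }(0,1).
\end{equation}
The function $Z(t):=t^{-4/3}\alpha(t)$ has negative derivative on $(0,1)$ and maps it onto $(0,\infty)$.
\end{lemma}
\begin{proof}
\step{1 (Existence)} Let $\mathcal E(a)$ be the right-hand side of \eqref{Hardy}, and let $\mathcal V(a)$ be the integral on the left. Both are multiplied by $\lambda^{5/3}$ under $a\mapsto\lambda^{4/3}a(\cdot/\lambda)$. Since $\mathcal E(a)\ge\int2a^{1/4}|\dot a|$, functions of finite energy are bounded and vanish at infinity. We may thus normalize $\max a=1$. Then $\mathcal E(a)\ge8/5$ and, for every $R>0$,
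\[
\int_0^Rt^{-2/3}a\,dt\le3R^{1/3},\qquad\int_R^\infty t^{-2/3}a\,dt\le R^{-2/3}\mathcal E(a).
\]
It follows that $c>0$ and that $\mathcal E$ is bounded along a minimizing sequence. A subsequence converges locally uniformly, and $\mathcal V$ converges along it to the value at the limit, which is positive. By lower semicontinuity the limit is an extremal.

\step{2 (Shape of an extremal)} The functional $\mathcal E-c\mathcal V$ is nonnegative and additive over the components of $\{a>0\}$. The restriction of an extremal to a component is therefore an extremal. The component must start at $0$, since otherwise a translation would increase $\mathcal V$. Thus $\{a>0\}=(0,\lambda)$, and \eqref{EL} holds there. If $\lambda$ were infinite, then $\ddot a$ would be bounded below by a positive constant for large $t$, which is impossible. We rescale so that $\lambda=1$ and call the result $\alpha$.

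By \eqref{EL}, $\alpha$ is convex near $1$. If $\dot\alpha(1^-)<0$, we replace $\alpha$ by an affine function on $(1-\eps,1+\eps)$. This lowers $\int\dot\alpha^2$ by an amount of order $\eps$ and changes the other terms by $O(\eps^{3/2})$, a contradiction. Hence $\dot\alpha(1)=0$. Finally, $2\ddot\alpha\ge-ct^{-2/3}$ shows that $\dot\alpha$ is bounded above, so $\alpha\les t$.

\step{3 (Ordering)} Let $\lambda>1$. The values of $\mathcal E-c\mathcal V$ at $\max\{\alpha,\alpha_\lambda\}$ and $\min\{\alpha,\alpha_\lambda\}$ add up to zero. Hence the maximum is an extremal, and it is smooth where it is positive. If $\alpha=\alpha_\lambda$ at a point of $(0,1)$, then their derivatives agree there. Both solve \eqref{EL}, so they would coincide on $(0,1)$, contradicting $\alpha_\lambda(1)>0$. Therefore $\alpha_\lambda>\alpha$ on $(0,1]$, and
\[
w:=\partial_\lambda\alpha_\lambda|_{\lambda=1}=\tfrac43\alpha-t\dot\alpha\ge0.
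\]
This function is not identically zero, and it solves $8\ddot w=-\alpha^{-3/2}w$. It is thus concave and positive on $(0,1)$, with $w\ges t$ near $0$. Since $\dot Z=-t^{-7/3}w$, the last assertion follows.
\end{proof}

Define $V\in C([0,\infty))$, smooth on $(0,\infty)$, by
\[
V(Z(t)):=t^{-1/3}\dot\alpha(t),\qquad V(0):=0,
\]
and let $\Sigma(z):=2\int_0^zV$. The graphs of the $\alpha_\lambda$ foliate the open quadrant, and they are the integral curves of
\begin{equation}\label{field}
\dot a=t^{1/3}V(t^{-4/3}a).
\end{equation}
Let $Y(z):=\frac43z-V(z)$. Then $Y(Z)=-t\dot Z>0$, and \eqref{EL} becomes
\begin{equation}\label{Veq}
Y\dot V=\frac c2+\frac V3-\frac1{4\sqrt z}.
\end{equation}

\begin{lemma}\label{convex}
We have $\ddot V>0$ and $\dot V\le1$ on $(0,\infty)$. The function $V$ has exactly one positive zero $z_0$, and $V^2\le\sqrt z$ on $[0,z_0]$.
\end{lemma}
\begin{proof}
Differentiating \eqref{Veq} gives
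\begin{equation}\label{Vsecond}
Y\ddot V=\dot V^2-\dot V+\tfrac18z^{-3/2}.
\end{equation}
Differentiating again, we see that $Y\dddot V=-\frac3{16}z^{-5/2}<0$ at every zero of $\ddot V$. Suppose that $\ddot V\le0$ somewhere. Then $\ddot V<0$ for all larger $z$, and by \eqref{Vsecond} the function $\dot V$ is eventually decreasing with values in $(0,1)$. Hence $V\le\ell z$ for large $z$, with some $\ell<1$. This means $t\dot\alpha\le\ell\alpha$ for small $t$. It follows that $\alpha\ges t^\ell$, which contradicts $\alpha\les t$. Therefore $\ddot V>0$.

If $\dot V>1$ somewhere, then \eqref{Vsecond} gives $\ddot V\ges1/z$ for large $z$. Then $\dot V\to+\infty$, which contradicts $Y>0$.

Since $V$ is strictly convex, vanishes at $0$ and takes both signs, it has exactly one positive zero $z_0=Z(t_m)$. Here $t_m$ is the unique maximum point of $\alpha$. On $(t_m,1)$, equation \eqref{EL} gives $\frac d{dt}(\dot\alpha^2-\sqrt\alpha)=-ct^{-2/3}\dot\alpha>0$. Hence $\dot\alpha^2\le\sqrt\alpha$ there, which is the last claim.
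\end{proof}

By \eqref{Veq}, the two sides of
\begin{equation}\label{HJ}
\tfrac53\Sigma-\tfrac83zV+V^2=\sqrt z-cz
\end{equation}
have the same derivative. They vanish at $0$, so the identity holds. It implies that for $0\le t_1<t_2$ and nonnegative $a\in H^1(t_1,t_2)$,
\begin{equation}\label{calib}
\int_{t_1}^{t_2}\sqrt a+\dot a^2-ct^{-2/3}a\,dt=\Big[t^{5/3}\Sigma(t^{-4/3}a)\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\big(\dot a-t^{1/3}V(t^{-4/3}a)\big)^2dt .
\end{equation}
If $t_1=0$, we require $a(0)=0$. The term at $t_1$ then vanishes, because $|\Sigma|\les1+z^2$ and $a^2/t\to0$. In this case the last integral is zero only if $a=0$ or $a=\alpha_\lambda$ on $(0,t_2)$ for some $\lambda$. Indeed, by \eqref{field}, $a$ coincides with a dilate on each component of $\{a>0\}$, and such a component must start at $0$. In particular the $\alpha_\lambda$ are the only extremals of \eqref{Hardy}.

We record some relations between the constants. Let
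\[
q:=c\sqrt{z_0},\qquad k:=\dot V(z_0)\in(0,1],\qquad\zeta:=\tfrac65(q-1),\qquad S_0:=-\Sigma(z_0)>0 .
\]
Evaluating \eqref{HJ} and \eqref{Veq} at $z_0$ yields
\begin{equation}\label{relations}
S_0=\tfrac12\zeta\sqrt{z_0},\qquad k\,z_0^{3/2}=\tfrac3{16}(2q-1).
\end{equation}
Since $\dot V$ is increasing, so is $(\Sigma(z)+S_0)/(z-z_0)^2$. This quotient equals $S_0/z_0^2$ at $0$ and $k$ at $z_0$. Hence
\begin{equation}\label{quad}
\Sigma(z)+S_0\ge S_0(1-z/z_0)^2\ \text{ for }z\ge0,\qquad\Sigma(z)+S_0\ge k(z-z_0)^2\ \text{ for }z\ge z_0,
\end{equation}
and $S_0\le kz_0^2$. By \eqref{relations}, the last inequality reads $\frac35(q-1)\le\frac3{16}(2q-1)$. We conclude that
\begin{equation}\label{qbound}
1<q\le\tfrac{11}6,\qquad0<\zeta\le1,\qquad t_*=\frac1{1+\zeta}\in[\tfrac12,1).
\end{equation}

\subsection{The Lagrange multiplier}

Let
\[
p(t):=ct^{-2/3}\ \text{ for }t<t_*,\qquad p(t):=\frac1{2\sqrt{a_0}}\ \text{ for }t\ge t_*.
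\]
Using $q=1+\frac56\zeta$, we compute
\begin{equation}\label{intp}
\int_0^1p\,dt=\frac{t_*^{1/3}}{\sqrt{z_0}}\Big(3q+\frac\zeta2\Big)=\frac{3t_*^{-2/3}}{\sqrt{z_0}}=C_* .
\end{equation}

\begin{proposition}\label{dual}
For every $a\in\X$ we have $e(a)\ge\int_0^1pa\,dt$. Equality holds if and only if $a=\bar\alpha$ or $a=\alpha_\lambda$ with $\lambda\le t_*$.
\end{proposition}
\begin{proof}
We dilate by the factor $1/t_*$. The interval becomes $(0,1+\zeta)$. The multiplier becomes $ct^{-2/3}$ on $(0,1)$ and $p_0:=1/(2\sqrt{z_0})$ on $(1,1+\zeta)$. In view of \eqref{calib} on $(0,1)$ and its equality case, it suffices to prove that
\[
\mathcal M(a):=\Sigma(a(1))+\int_1^{1+\zeta}\dot a^2+\sqrt a-p_0a\,dt\ge0
\]
for all nonnegative $a\in H^1(1,1+\zeta)$, with equality exactly for $a\equiv0$ and $a\equiv z_0$.

Let $\phi(z):=(\sqrt z-\sqrt{z_0})^2/(2\sqrt{z_0})$. Then $\sqrt z-p_0z=\phi(0)-\phi(z)$ and $\zeta\phi(0)=S_0$, so that
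\begin{equation}\label{Mform}
\mathcal M(a)=\Sigma(a(1))+S_0+\int_1^{1+\zeta}\dot a^2-\phi(a)\,dt .
\end{equation}
Thus $\mathcal M(0)=\mathcal M(z_0)=0$, and $\mathcal M(a)=\mathcal M(\max\{a,z_0\})+\mathcal M(\min\{a,z_0\})$. We may therefore treat $a\ge z_0$ and $a\le z_0$ separately.

\step{1 (Profiles above $z_0$)} Let $w:=a-z_0\ge0$. Then $\phi(a)\le k_1w^2$ with
\[
k_1:=\frac1{8z_0^{3/2}}=\frac{2k}{3(2q-1)},
\]
and $\int w^2\le2\zeta w(1)^2+\zeta^2\int\dot w^2$. We have
\[
2\zeta k_1=\frac{8(q-1)}{5(2q-1)}\,k<k,\qquad\zeta^2k_1<\frac{\zeta k}2<1 .
\]
By \eqref{Mform} and \eqref{quad}, $\mathcal M(a)>0$ unless $w\equiv0$.

\step{2 (Profiles below $z_0$)} The functional $\mathcal M$ attains its minimum on $\{0\le a\le z_0\}$. It suffices to show that a minimizer $a$ different from $0$ and $z_0$ would have $\mathcal M(a)>0$. By Step 1, $a$ is also minimal among all nonnegative functions. Let $b:=a(1)$.

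Suppose first that $a(t_1)=0$ for some $t_1\in[1,1+\zeta]$. By \eqref{calib} on $(1,t_1)$,
\[
\mathcal M(a)\ge\int_1^{t_1}(ct^{-2/3}-p_0)a\,dt+\int_{t_1}^{1+\zeta}\sqrt a-p_0a\,dt .
\]
By \eqref{qbound} we have $p_0=c/(2q)<c/2<ct^{-2/3}$ on $[1,1+\zeta]$. Also $\sqrt a-p_0a\ge\frac12\sqrt a$. Hence $\mathcal M(a)>0$.

Suppose now that $a>0$. The Euler-Lagrange equations are
\[
2\ddot a=\frac1{2\sqrt a}-p_0\ge0,\qquad\dot a(1)=V(b),\qquad\dot a(1+\zeta)=0 .
\]
In particular $b<z_0$, since otherwise $a\equiv z_0$. The function $a$ is nonincreasing, so $\ddot a$ is nondecreasing and $|\dot a|$ is concave. Therefore $\int\dot a^2\ge\frac13\zeta V(b)^2$. Moreover $\dot a^2+\phi(a)$ is constant, equal to $V(b)^2+\phi(b)$. We insert this in \eqref{Mform} and use \eqref{quad}. With $y:=\sqrt{b/z_0}\in(0,1)$, we obtain
\[
\frac{\mathcal M(a)}\zeta\ge\frac{\Sigma(b)+S_0}\zeta-\phi(b)-\frac{V(b)^2}3\ge\phi(0)\,y(2+y)(1-y)^2-\frac{V(b)^2}3 .
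\]
If $y\le1/3$, then $(2+y)(1-y)^2\ge8/9$, while Lemma \ref{convex} gives $V(b)^2\le\sqrt b=2\phi(0)y$. The right-hand side is thus positive. If $y\ge1/3$, we use that $V$ lies above its tangent at $z_0$. Together with \eqref{relations} and \eqref{qbound}, this gives
\[
V(b)^2\le k^2z_0^2(1-y^2)^2=\tfrac38k(2q-1)\phi(0)(1-y^2)^2\le\phi(0)(1+y)^2(1-y)^2 .
\]
Since $y(2+y)>\frac13(1+y)^2$ for $y\ge1/3$, the right-hand side is again positive.
\end{proof}

\subsection{The distribution of the lengths}

\begin{proposition}\label{lengths}
Equation \eqref{renewal} has a unique positive solution $N$ on $(0,t_*]$. It has no atoms and charges every subinterval. For every Lipschitz $\Phi:L^1(0,1)\to\R$ with $\Phi(0)=0$,
\begin{equation}\label{blowup}
\lim_{\eps\to0}\eps^{4/3}\int\Phi\big(\eps^{-4/3}a(\eps\,\cdot)\big)\,d\nu_*(a)=c_1\int_0^\infty\Phi(\alpha_\lambda)\,\frac{d\lambda}{\lambda^{7/3}} .
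\end{equation}
\end{proposition}
\begin{proof}
We write $t=t_*e^{-s}$ and $\lambda=t_*e^{-s'}$, and denote by $\widetilde N$ the image of $N$ in the variable $s'\ge0$. Functions of $s$ are extended by zero to $s\le0$.

\step{1 (Existence)} Let
\[
g(s):=\frac1{2\sqrt{Z(e^{-s})}}-c .
\]
By \eqref{EL}, $2t^{2/3}\ddot\alpha_\lambda(t)=g(s-s')$. By Lemma \ref{needle}, $g$ decreases strictly from $+\infty$ to $-c$. It is integrable near $s=0$ because $\dot\alpha$ is bounded near $t=1$. At $t=t_*$ we have $\alpha_\lambda=\dot\alpha_\lambda=0$ for $\lambda\le t_*$, as well as $\bar\alpha=a_0$ and $\dot{\bar\alpha}=0$. Integrating twice from $t_*$, we see that \eqref{renewal} holds if $\widetilde N$ is locally finite and
\begin{equation}\label{volterra}
g*\widetilde N=G\quad\text{a.e.\ on }(0,\infty),\qquad G(s):=-\frac1{a_0}\,g\big(s+\log(1/t_m)\big).
\end{equation}
The function $G$ is bounded and strictly increasing, with $G(0^+)=(2q-1)/(2a_0\sqrt{z_0})>0$. Its distributional derivative $dG$ on $\R$ is therefore a finite positive measure.

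Consider
\[
\Pi(\xi):=\xi\hat g(\xi)=-c+\int_0^\infty(1-e^{-\xi s})|\dot g(s)|\,ds .
\]
It is strictly increasing on $(0,\infty)$, with completely monotone derivative. Moreover
\[
\hat g(4/3)=2\int_0^1t\ddot\alpha\,dt=2\big[t\dot\alpha-\alpha\big]_0^1=0.
\]
By Bernstein's theorem, $1/\Pi$ is the Laplace transform on $(4/3,\infty)$ of a positive measure $U$. The positive measure $\widetilde N:=U*dG$ then has transform $\xi\hat G/\Pi=\hat G/\hat g$, so it solves \eqref{volterra}.

An atom of $\widetilde N$ would make $g*\widetilde N$ unbounded, since $g(0^+)=+\infty$. On an interval without mass, $g*\widetilde N$ would be nonincreasing. Both contradict \eqref{volterra}.

\step{2 (Uniqueness)} Let $N$ be any positive measure satisfying \eqref{renewal} for a.e.\ $t$. Let $\mu$ be the image of $\lambda^{4/3}N$ in the variable $s'$, and let $\beta(s):=\alpha(e^{-s})$. Then
\begin{equation}\label{conv}
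\beta*\mu(s)=1-\bar\alpha(t_*e^{-s})/a_0\qquad\text{for a.e.\ }s>0 .
\end{equation}
Since $\beta$ is continuous and positive on $(0,\infty)$, the mass of $\mu$ on unit intervals is uniformly bounded. Thus $\hat\mu$ is finite on $(0,\infty)$, and it is determined by \eqref{conv}.

\step{3 (Scaling limit)} We have $\beta\les e^{-s}$ and $\hat\beta(0)=1/c_1$. For $\xi=iy$ with $y\ne0$, two integrations by parts give
\[
\hat\beta(\xi)=\int_0^1t^{\xi-1}\alpha\,dt=\frac{\Pi(\frac43+\xi)}{2\xi(\xi+1)(\xi+\frac43)} .
\]
This is not zero, because $\Pi(4/3)=0$ implies
\[
\operatorname{Re}\Pi(\tfrac43+iy)=\int_0^\infty e^{-4s/3}(1-\cos ys)|\dot g|\,ds>0 .
\]
By \eqref{conv}, every vague limit $\mu_\infty$ of the translates $\mu(\cdot+s)$, as $s\to+\infty$, satisfies $\beta*\mu_\infty=1$. We apply Wiener's theorem to mollifications of $\mu_\infty-c_1ds$ and obtain $\mu_\infty=c_1ds$.

The function $\lambda\mapsto\lambda^{-4/3}\Phi(\alpha_\lambda)$ is continuous and bounded by $C\min\{\lambda,1/\lambda\}$. Hence
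\[
\eps^{4/3}\int\Phi(\alpha_{\lambda/\eps})\,dN(\lambda)\to c_1\int_0^\infty\lambda^{-4/3}\Phi(\alpha_\lambda)\,\frac{d\lambda}\lambda .
\]
The trunk contributes $O(\eps)$ to \eqref{blowup}, since $\bar\alpha\les t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
For admissible $\nu$, Proposition \ref{dual} and \eqref{intp} give
\[
I(\nu)\ge\iint pa\,dt\,d\nu=C_*.
\]
Equality holds exactly when $\nu$ is concentrated on $\bar\alpha$ and the $\alpha_\lambda$ with $\lambda\le t_*$. In that case the constraint on $(t_*,1)$ forces $\nu(\{\bar\alpha\})=1/a_0$, and the constraint on $(0,t_*)$ is \eqref{renewal}. Proposition \ref{lengths} concludes the proof.
\end{proof}

\subsection{Approximation by discrete measures}

For the upper bound we replace $\nu_*$ by finitely many profiles in the bulk and a geometric cascade in a thin boundary layer.

\begin{lemma}\label{discrete}
For every $\eps>0$ there are $t_0\in(0,1/4)$, $N_0>0$, integers $J\ge1$ and $k_0\ge0$, and profiles $a_j\in\X$, $j>-J$, with the following properties. Let $(t_j,N_j):=(t_0,N_0)$ for $j\le0$, and $(t_j,N_j):=(8^{-j}t_0,16^{j+k_0}N_0)$ for $j\ge1$.
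\begin{enumerate}
\item[(i)] Each $\sqrt{a_j}$ is smooth and constant near $t=1$. It is supported in $[t_1,1]$ if $j\le0$, and in $[t_{j+1},t_{j-1}]$ if $j\ge1$.
\item[(ii)] With constants independent of $j$, we have $\max\sqrt{a_j}\sim t_j^{2/3}$ and $|\frac d{dt}\sqrt{a_j}|\les t_j^{-1/3}$.
\item[(iii)] $\sum_jN_ja_j=1$ on $(0,1]$, and $\sum_jN_je(a_j)\le C_*+\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose smooth functions $\psi_j\ge0$, $j\ge0$, with $\sum\psi_j^2=1$ on $(0,1]$ and $|\dot\psi_j|\les1/t_j$. We take $\psi_0$ supported in $[t_1,1]$, and $\psi_j$ supported in $[t_{j+1},t_{j-1}]$ for $j\ge1$. Then $\psi_0=1$ on $[t_0,1]$ and $\psi_j(t_j)=1$. Let also $0\le\psi\le1$ be smooth, with $\psi=0$ on $[0,t_0]$, $\psi=1$ on $[2t_0,1]$ and $|\dot\psi|\les1/t_0$.

For every $\eta>0$, Poincar\'e's inequality on $(0,2t_0)$ gives
\[
e(\psi^2a)\le(1+\eta)e(a)+C_\eta\int_0^{2t_0}\dot a^2dt .
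\]
By dominated convergence, the image of $\nu_*$ under $a\mapsto\psi^2a$ has energy at most $C_*+\eps/2$ if $t_0$ is small. After discarding the zero profile, this image is a finite measure on a compact subset of $H^1$, with barycenter $\psi^2$.

The functional $e$ is continuous in $H^1$. We can therefore approximate this measure, in energy, by finite sums of Dirac masses whose barycenters $\hat m$ converge to $\psi^2$ in $H^1$. We may assume that the profiles are supported in $[t_0,1]$ and have smooth square roots which are constant near $1$. To achieve this, first approximate by smooth nonnegative functions $\tilde a$, and then pass to $\varphi^2(\tilde a+\eta)$, where $\varphi$ is a cutoff function equal to $1$ on $\supp\tilde a$. Reducing the weights slightly, we may also assume $\hat m<1$.

The remainder $\tilde m:=\psi_0^2-\hat m=\psi_0^2(1-\hat m)$ has a smooth square root and converges in $H^1$ to $\psi_0^2-\psi^2$. We add the profile $t_0^{4/3}\tilde m$ with weight $t_0^{-4/3}$. If the approximation is fine enough, its cost is $\les t_0^{1/3}$.

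We now have finitely many profiles with barycenter $\psi_0^2$. For $N_0$ small, we replace a profile $a$ of weight $w$ by $i:=\lceil w/N_0\rceil$ copies of $wa/(iN_0)$, each of weight $N_0$. This preserves the barycenter and changes the energy arbitrarily little. It defines the $a_j$ with $j\le0$.

Finally, we choose $k_0$ with $16^{k_0}N_0\sim t_0^{-4/3}$ and set $a_j:=\psi_j^2/N_j$ for $j\ge1$. Then $N_j\sim t_j^{-4/3}$ and $N_je(a_j)\les t_j^{1/3}$. The total additional cost is $\les t_0^{1/3}$, which is less than $\eps/2$ for small $t_0$.
\end{proof}

\section{Lower bound}\label{sec:lower}

\begin{proposition}\label{lower}
Assume \eqref{regime}. Every sequence of admissible pairs of finite energy satisfies $\liminf F^+(u_n,A_n)\ge C_*$. If $F^+(u_n,A_n)\to C_*$, then assertions (i) and (ii) of Theorem \ref{main} hold.
\end{proposition}

The observed profiles need not have finite energy $e$, so we relax it. For $M\ge1$, extend $a$ by zero to $(-1,0)$ and let
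\[
e_M(a):=\int_0^1\min\{\sqrt a,Ma\}\,dt+\min_{v\in H^1(-1,1)}\int_{-1}^1\dot v^2+M(v-a)^2dt .
\]
The functionals $e_M$ are continuous on $\X$ and increase to $e$ as $M\to+\infty$. We write $\|a\|_1$ for the $L^1$ norm.

\begin{lemma}\label{compact}
Let $\nu_n$ be positive measures on $\X$ such that $\int a\,d\nu_n\to1$ in $L^2(0,1)$ and
\[
\sup_M\limsup_n\int e_M\,d\nu_n<\infty .
\]
Then, up to a subsequence, $\|a\|_1\nu_n$ converges narrowly on $\X$ to $\|a\|_1\nu$ for some admissible $\nu$. Moreover, $\liminf_n\int e_M\,d\nu_n\ge\int e_M\,d\nu$ for every $M$.
\end{lemma}
\begin{proof}
Fix $K\ge1$. Let $\mathcal K_M:=\{a\in\X:e_M(a)\le K\|a\|_1\}$ and $\mathcal K:=\bigcap_M\mathcal K_M$. Let $a\in\mathcal K_M$, with optimal function $v$. Since $a=0$ on $(-1,0)$,
\[
\|v\|_\infty^2\les\|v\|_{H^1}^2\les K\|a\|_1,\qquad\|v-a\|_{L^2}^2\le K\|a\|_1/M .
\]
In particular $\|a\|_1\les K$.

We claim that $\|a\|_1$ is also bounded below for large $M$. Let $\delta:=(2K)^{-2}$ and $M\ge2K$. On $\{a\le\delta\}$ we have $\min\{\sqrt a,Ma\}\ge2Ka$, so that $\int_{\{a>\delta\}}a\ge\frac12\|a\|_1$. If $\|v\|_\infty\le\delta/2$, then
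\[
K\|a\|_1\ge\frac M4\int_{\{a>\delta\}}a^2dt\ge\frac{M\delta}8\|a\|_1,
\]
which is false for large $M$. Hence $\|v\|_\infty>\delta/2$, and $\|a\|_1\ges\delta^2/K$.

It follows that every sequence $a_i\in\mathcal K_{M_i}$ with $M_i\to+\infty$ has a subsequence converging in $\X$. The limit lies in $\mathcal K$, by continuity and monotonicity of $e_M$. Thus $\mathcal K$ is compact, and each of its neighborhoods contains $\mathcal K_M$ for some $M$. The complement of $\mathcal K_M$ has measure at most $K^{-1}\int e_M\,d\nu_n$ with respect to $\|a\|_1\nu_n$. Prokhorov's theorem now gives the convergence.

For bounded $\varphi$, the function $a\mapsto\|a\|_1^{-1}\int\varphi a\,dt$ is bounded and continuous on $\X$. Hence $\nu$ is admissible. The last assertion holds because $e_M/\|a\|_1$ is continuous and nonnegative.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
We may assume that $F^+(u_n,A_n)\to F<\infty$. We regard all functions as functions of $x'$ and $t=1-x_3/T$. By the definition of the average, for every $G\in L^1(Q_L)$,
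\begin{equation}\label{fubini}
\av{\frac1{\pi r_0^2}\int_{\B'(y,R)}G\,dx'}=\frac1{\theta L^2}\int_{Q_L}G\,dx' .
\end{equation}
Since $\gamma\to+\infty$, we have $m\to1$ in $L^2(0,1)$.

\step{1 (The superconducting set)} Let $\eta>0$ be small. By Young's inequality and the co-area formula, there is $s\in(\eta,1-\eta)$ such that $E:=\{f>s\}$ and its slices $E_t$ satisfy
\begin{equation}\label{perim}
h^2\sigma_\eta T\int_0^1\Per E_t\,dt\le\int_{Q_L\times(0,T)}\omega(f)|\nabla'f|^2+h^2W(f)\,dx .
\end{equation}
Here $h^2\sigma_\eta:=\int_\eta^{1-\eta}2h\sqrt{\omega W}\,ds$, and $\sigma_\eta\to\sigma$ as $\eta\to0$ by \eqref{MMconst}. The properties of $\chi$ and $W$ imply the pointwise bound
\[
|\chi(f)-\1_E|+|f^2-\1_E|\le C\eta\1_E+C_\eta W(f).
\]
Indeed, the left-hand side is at most $C\eta\1_E$ where $|f-1|<\eta$, and at most $C_\eta W(f)$ elsewhere. Now $\int_{Q_L\times(0,T)}W(f)\les\tau\theta L^2T$, and $\tau\to0$. We let $\eta=\eta_n$ tend to zero so slowly that $C_\eta\tau\to0$. Then
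\begin{equation}\label{L1close}
\int_0^1|E_t|\,dt\les\theta L^2,\qquad\int_0^1\!\int_{Q_L}|\chi(f)-\1_E|+|f^2-\1_E|\,dx'dt=o(\theta L^2).
\end{equation}
Define $\tilde a=\tilde a_{y,R}$ and $b=b_{y,R}$ in the same way as $a_{y,R}$, with $\chi(f)$ and $\1_E$ in place of $|u|^2$. By \eqref{fubini} and \eqref{L1close},
\begin{equation}\label{same}
\av{\tilde a}=m,\qquad\av{\|\tilde a-b\|_1+\|a_{y,R}-b\|_1}\to0 .
\end{equation}

\step{2 (Interfacial energy)} Consider the isoperimetric deficit
\[
\mathcal D(t):=\frac1{2\pi r_0}\Per\big(E_t\cap\B'(y,R)\big)-\sqrt{b(t)}\ge0 .
\]
For a.e.\ $(y,R)$, the perimeter of $E_t\cap\B'(y,R)$ is at most the perimeter of $E_t$ inside the disk plus the length of $E_t\cap\partial\B'(y,R)$. Its integral over $y$ is therefore at most $\pi R^2\Per E_t+2\pi R|E_t|$. Using $r_0=2\sigma/\tau$, we obtain
\[
\av{\sqrt{b(t)}+\mathcal D(t)}\le\frac{\sigma\Per E_t}{\theta\tau L^2}+\frac{|E_t|}{\Lambda\theta L^2}.
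\]
We also have $\min\{\sqrt{\tilde a},M\tilde a\}\le\sqrt b+M|\tilde a-b|$. With \eqref{perim}, \eqref{L1close} and \eqref{same}, this gives for fixed $M$
\begin{equation}\label{part1}
\av{\int_0^1\min\{\sqrt{\tilde a},M\tilde a\}+\mathcal D\,dt}\le\frac1{TL^2h^2\theta\tau}\int_{Q_L\times(0,T)}\omega(f)|\nabla'f|^2+h^2W(f)\,dx+o(1).
\end{equation}

\step{3 (Field energy)} For $t\in(-1,1)$ we consider the flux deficit
\[
v(t):=\frac1{\pi r_0^2h}\int_{\B'(y,R)}(\bext-B_3)\,dx' .
\]
Since $\Div B=0$ and $B'=H'$, we have
\[
\dot v=-\frac T{\pi r_0^2h}\big(\1_{\B'(0,R)}*\Div'H'\big)(y).
\]
Lemma \ref{disks} and \eqref{scales} show that $v\in H^1(-1,1)$ for a.e.\ $(y,R)$, and that
\begin{equation}\label{part2}
\av{\int_{-1}^1\dot v^2dt}\le\frac\Lambda{2\Lambda_1}\,\frac1{TL^2h^2\theta\tau}\int_{Q_L\times(0,2T)}|H'|^2dx .
\end{equation}
Here $2\Lambda_1=\Lambda-4\log\Lambda$, so the first factor tends to $1$.

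Next, $\tilde a-v=(\pi r_0^2)^{-1}\int_{\B'(y,R)}(H_3/h+\theta m)\,dx'$, also for $t<0$. The Cauchy-Schwarz inequality, together with $R_+=d/\Lambda$ and $\tau\le\theta$, gives
\begin{equation}\label{part3}
\av{\int_{-1}^1(v-\tilde a)^2dt}\le\frac1{\Lambda_1\Lambda^2}\Big(\frac1{TL^2h^2\theta^2}\int_{Q_L\times(0,2T)}H_3^2\,dx+\int_0^1m^2dt\Big)\to0 .
\end{equation}

\step{4 (Conclusion)} Adding \eqref{part1}, \eqref{part2} and \eqref{part3}, we find that for every $M$
\begin{equation}\label{key}
\limsup_{n\to+\infty}\av{e_M(\tilde a)+\int_0^1\mathcal D\,dt}\le F .
\end{equation}
Let $\nu_n$ be the image under $(y,R)\mapsto\tilde a_{y,R}$ of the measure defining $\av{\cdot}$, restricted to $\X$. Lemma \ref{compact} provides a subsequence and an admissible limit $\nu$. Letting $M\to+\infty$ in \eqref{key}, we obtain along this subsequence
\[
I(\nu)+\limsup_{n\to+\infty}\av{\int_0^1\mathcal D\,dt}\le F .
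\]
By Theorem \ref{limit}, $F\ge C_*$.

Suppose now that $F=C_*$. Then $\nu=\nu_*$ and the averaged deficit tends to zero. Since the limit is unique, this holds along the whole sequence. If $\Phi$ is Lipschitz on $L^1$ with $\Phi(0)=0$, then $\Phi(a)/\|a\|_1$ is bounded and continuous on $\X$. Hence $\av{\Phi(\tilde a)}\to\int\Phi\,d\nu_*$. By \eqref{same}, the same is true for $b$ and for $a_{y,R}$. This proves (ii).

For (i), we apply the quantitative isoperimetric inequality where $b(t)\le2a_0$, and the trivial bound elsewhere. This yields
\[
\inf_D\frac{|(E_t\cap\B'(y,R))\triangle D|}{\pi r_0^2}\les\sqrt{b(t)\mathcal D(t)}+(b(t)-a_0)_+ .
\]
We integrate in $t$ and average. The first term tends to zero by the Cauchy-Schwarz inequality. The second tends to $\iint(a-a_0)_+dt\,d\nu_*$, which is zero because $\nu_*$-almost every profile is bounded by $a_0$. Finally, \eqref{L1close} allows us to replace $\1_E$ by $|u|^2$.
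\end{proof}

\section{Upper bound}\label{sec:upper}

\begin{proposition}\label{upper}
Under assumption \eqref{regime}, $\limsup_{n\to+\infty}\inf\wE\le C_*$.
\end{proposition}

We fix $\eps>0$, the wall $(f_*,A_*)$ from Lemma \ref{walllemma} and the profiles from Lemma \ref{discrete}. Throughout this section, implicit constants may depend on these data.

\subsection{Construction of a single needle}

We use cylindrical coordinates $(s,\vartheta,x_3)$.

\begin{lemma}\label{single}
Let $\bar r\ge8\xi_0$ and let $r:\R\to[0,\bar r/2]$ be smooth. There are Lipschitz functions $f,\Psi$ of $(s,x_3)$ with the following properties. They vanish where $r=0$, and $f=0$, $\Psi=\pi r^2$ for $s\ge\bar r$. The potential
\[
A^\circ:=\frac{h(\pi s^2-\Psi)}{2\pi s}\,e_\vartheta
\]
is locally Lipschitz, and $B^\circ:=\nabla\times A^\circ$ satisfies $|\partial_3f|+|(B^\circ)'|\les|\dot r|$. For every $x_3$,
\begin{equation}\label{slice}
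\int_{\B'(0,\bar r)}|\nabla'f|^2+f^2|A^\circ|^2+h^2\big((1-f^2)^2-1\big)+(B_3^\circ-h)^2dx'\le2\pi h^2(\sigma+\eps)r+C .
\end{equation}
\end{lemma}
\begin{proof}
Let $\hat r:=\max\{r,4\xi_0\}$ and $\xi:=(s^2-\hat r^2)/(2\hat r)$, and define
\[
f:=\frac{r^2}{\hat r^2}f_*(\xi),\qquad\Psi:=\frac{r^2}{\hat r^2}\Big(\pi s^2-\frac{2\pi\hat r}hA_*(\xi)\Big).
\]
Near the axis we have $\xi<-\xi_0$, so $\Psi=\pi s^2r^2/\hat r^2$ there. For $s\ge2\hat r$ we have $\xi\ge\xi_0$, so $f=0$ and $\Psi=\pi r^2$. In the wall $\{|\xi|\le\xi_0\}$ we have $s\sim\hat r$ and $|\partial_3\xi|\les|\dot r|$. It follows that $|\partial_3f|\les|\dot r|$ and $|\partial_3\Psi|\les s|\dot r|$. Since $|(B^\circ)'|=h|\partial_3\Psi|/(2\pi s)$, the pointwise bounds hold.

If $r<4\xi_0$, the integrand in \eqref{slice} is bounded and supported in $\{s\le8\xi_0\}$. If $r\ge4\xi_0$, then
\[
A^\circ=\frac rsA_*(\xi)e_\vartheta,\qquad B_3^\circ=\dot A_*(\xi),\qquad|\nabla'f|=\frac sr|\dot f_*(\xi)|.
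\]
The integrand is then supported in the wall, where $s^2/r^2=1+O(1/r)$. Since $s\,ds=r\,d\xi$, estimate \eqref{slice} follows from \eqref{cutwall}.
\end{proof}

\subsection{Proof of the upper bound}

\begin{proof}[Proof of Proposition \ref{upper}]
\step{1 (Geometry)} Let $\ell_j:=d\sqrt{\pi/N_j}$. By \eqref{scales}, $d^2/T^2=4/(\gamma\Lambda)\to0$, so $L/\ell_0\to+\infty$. We multiply all $N_j$, and divide all $a_j$, by a common factor tending to $1$. In this way we may assume that $L/\ell_0$ is an integer. The needles of the $j$-th family are centered at the points of
\[
\Gamma_j:=\ell_0\big(\Z^2+(j/J,0)\big)\ \text{ for }j\le0,\qquad\Gamma_j:=\ell_j\big(\Z^2+(\tfrac12,\tfrac12)\big)\ \text{ for }j\ge1 .
\]
For $j\ge1$ we have $\ell_j=4^{-j-k_0}\ell_0$. Hence $\dist(\Gamma_i,\Gamma_j)\ges\ell_j$ whenever $i<j$. We keep only the families $j\le j_*$, where $j_*$ is the largest index with $t_{j_*}\ge\gamma^{-5/4}$. We set
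\[
r_j(x_3):=r_0\sqrt{a_j(1-|x_3|/T)},\qquad S_j:=\pi r_j^2,\qquad\bar r_j:=2\max r_j,
\]
with $r_j:=0$ outside the sample. The volume fraction $\bar m:=\sum_{j\le j_*}S_j/\ell_j^2$ lies in $[0,\theta]$, and it equals $\theta$ at depths $t\ge t_{j_*}$. Therefore
\begin{equation}\label{meanfield}
\int_{-T}^T(\bar m-\theta)^2dx_3\les T\theta^2\gamma^{-5/4}=o(T\theta\tau).
\end{equation}

Let $I_j$ be the set of heights whose depth $t=1-|x_3|/T$ satisfies $t>t_1/2$ if $j\le0$, and $t_{j+1}/2<t<2t_{j-1}$ if $j\ge1$. Each $I_j$ meets a bounded number of sets $I_i$, and for these $t_i\sim t_j$. By Lemma \ref{discrete},
\[
\bar r_j\sim r_0t_j^{2/3},\qquad\ell_j\sim\frac{\bar r_j}{\sqrt\theta},\qquad|I_j|\les Tt_j,\qquad\bar r_j|\dot r_j|\les\mu_j:=\frac{r_0^2t_j^{1/3}}T .
\]
Since $t_j\ge\gamma^{-5/4}\ge\tau^{5/4}$, we have uniformly in $j\le j_*$
\[
\bar r_j\ges\tau^{-1/6}\to+\infty,\qquad\frac{\bar r_j}{Tt_j}\les\tau^{1/12}\to0 .
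\]
Thus, for large $n$, the tubes $Z_{j,y}:=\B'(y,2\bar r_j)\times I_j$ with $y\in\Gamma_j$ are pairwise disjoint. Each contains the $\bar r_j$-neighborhood of its core $\B'(y,\bar r_j)\times\supp r_j$. Moreover, by \eqref{scales},
\begin{equation}\label{errors}
\sum_{j\le j_*}\frac{|I_j|(1+\mu_j^2)}{\ell_j^2}\les T\theta\tau\sum_{j\le j_*}t_j^{1/3}\Big(\frac1{\bar r_j}+\frac1\Lambda\Big)=o(T\theta\tau).
\end{equation}

\step{2 (Superposition)} Let $f_{j,y}$, $\Psi_{j,y}$, $A^\circ_{j,y}$ be given by Lemma \ref{single} for the radius $r_j$ and the axis through $y$. Let $G_j$ be a periodic solution of
\[
-\Delta'G_j=\sum_{y\in\Gamma_j}\delta_y-\ell_j^{-2}.
\]
Then $|\nabla'G_j|\les1/\dist(\cdot,\Gamma_j)$. Near each $y\in\Gamma_j$, the function $G_j+\frac1{2\pi}\log|x'-y|$ is smooth, with gradient $O(1/\ell_j)$. With $\nabla^\perp:=(-\partial_2,\partial_1,0)$ we define
\[
\tilde A:=\frac{\bext}2(-x_2,x_1,0)+h\sum_{j\le j_*}\Big(S_j\nabla^\perp G_j+\sum_{y\in\Gamma_j}\frac{S_j-\Psi_{j,y}}{2\pi|x'-y|}\,e_\vartheta\Big),
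\]
where $e_\vartheta$ refers to the axis through $y$. The singularities on the axes cancel. Outside the cores, the field $\tilde B:=\nabla\times\tilde A$ is
\begin{equation}\label{outside}
\tilde B_3=h+h(\bar m-\theta),\qquad\tilde B'=-h\sum_{j\le j_*}\dot S_j\nabla'G_j .
\end{equation}
In particular $\tilde B=\bext e_3$ outside the sample.

\step{3 (The Meissner effect)} We now remove from each core the field generated by the other needles. In $Z_{j,y}$ the difference $\tilde A-A^\circ_{j,y}$ is smooth. Its curl $\hat B$ satisfies
\[
|\hat B|\les\beta_j(x_3):=|\bar m-\theta|+\mu_j/\ell_j .
\]
Taking $y$ as the origin, we write $\tilde A-A^\circ_{j,y}=\nabla\varphi_{j,y}+\hat A_{j,y}$ in the radial gauge
\[
\hat A_{j,y}(x):=\int_0^1\operatorname{diag}(\lambda,\lambda,1)\big(\hat B(\lambda x',x_3)\times x'\big)\,d\lambda .
\]
Then $|\hat A_{j,y}|\les\bar r_j\beta_j$. Let $\eta_{j,y}\in C_c^\infty(Z_{j,y})$ be translates of a cutoff function which equals $1$ on the core and satisfies $|\nabla\eta_{j,y}|\les1/\bar r_j$. We define
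\[
A:=\tilde A-\sum_{j,y}\eta_{j,y}\hat A_{j,y},\qquad u:=\sum_{j,y}f_{j,y}e^{i\varphi_{j,y}} .
\]
This pair is admissible. In each core it is gauge equivalent to $(f_{j,y},A^\circ_{j,y})$, and outside the cores $u=0$. The difference $B-\tilde B$ is supported in the tubes, and it is bounded by $C\beta_j$ in $Z_{j,y}$. By \eqref{meanfield} and \eqref{errors},
\begin{equation}\label{corr}
\int_{Q_{L,T}}|B-\tilde B|^2dx=o(TL^2\theta\tau).
\end{equation}

\step{4 (The energy)} We use \eqref{bulk}. By Lemma \ref{single}, a core of the $j$-th family contributes at most
\[
2\pi h^2(\sigma+\eps)\int r_j\,dx_3+C|I_j|(1+\mu_j^2).
\]
Outside the cores the integrand is $(B_3-h)^2+|B'|^2$. By \eqref{corr}, \eqref{outside} and \eqref{meanfield}, only $|\tilde B'|^2$ contributes at leading order. We have
\[
\int_{Q_L\cap\{\dist(\cdot,\Gamma_j)>\bar r_j\}}|\nabla'G_j|^2dx'=\frac{L^2}{\ell_j^2}\Big(\frac1{2\pi}\log\frac{\ell_j}{\bar r_j}+O(1)\Big)=\frac{L^2}{\ell_j^2}\Big(\frac\Lambda{4\pi}+O(1)\Big).
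\]
If $i\ne j$ and $I_i\cap I_j\neq\emptyset$, the separation of the lattices gives
\[
\int_{Q_L}|\nabla'G_i||\nabla'G_j|\,dx'\les\frac{L^2}{\ell_j^2}.
\]
Since $|\dot S_j|\les\mu_j$, all error terms are controlled by \eqref{errors}. We conclude that
\begin{multline*}
\EGL(u,A)-2TL^2h^2(1-\theta^2)\\
\le h^2\sum_{j\le j_*}\frac{L^2}{\ell_j^2}\int_{-T}^T2\pi(\sigma+\eps)r_j+\frac\Lambda{4\pi}\dot S_j^2\,dx_3+o(TL^2\theta\tau).
\end{multline*}
Inserting $\ell_j^{-2}=\theta N_j/(\pi r_0^2)$ and the two expressions for $\tau$ in \eqref{scales}, we obtain
\[
\limsup_{n\to+\infty}\wE(u,A)\le\Big(1+\frac\eps\sigma\Big)\sum_jN_je(a_j)\le\Big(1+\frac\eps\sigma\Big)(C_*+\eps).
\]
Since $\eps$ was arbitrary, the proof is complete.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Bog} E.~B. Bogomol'nyi, The stability of classical solutions, \emph{Sov. J. Nucl. Phys.} 24 (1976), 449--454.
\bibitem{CHMO} S.~J. Chapman, S.~D. Howison, J.~B. McLeod and J.~R. Ockendon, Normal/superconducting transitions in Landau-Ginzburg theory, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 119 (1991), 117--124.
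\bibitem{CCKO} R. Choksi, S. Conti, R.~V. Kohn and F. Otto, Ground state energy scaling laws during the onset and destruction of the intermediate state in a type I superconductor, \emph{Comm. Pure Appl. Math.} 61 (2008), 595--626.
\bibitem{CKO} R. Choksi, R.~V. Kohn and F. Otto, Energy minimization and flux domain structure in the intermediate state of a type-I superconductor, \emph{J. Nonlinear Sci.} 14 (2004), 119--171.
\bibitem{Conti} S. Conti, Branched microstructures: scaling and asymptotic self-similarity, \emph{Comm. Pure Appl. Math.} 53 (2000), 1448--1474.
\bibitem{CGOS} S. Conti, M. Goldman, F. Otto and S. Serfaty, A branched transport limit of the Ginzburg-Landau functional, \emph{J. \'Ec. polytech. Math.} 5 (2018), 317--375.
\bibitem{COS} S. Conti, F. Otto and S. Serfaty, Branched microstructures in the Ginzburg-Landau model of type-I superconductors, \emph{SIAM J. Math. Anal.} 48 (2016), 2994--3034.
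\bibitem{CGO} A. Cosenza, M. Goldman and F. Otto, Sharp upper bound for a branched transport problem coming from Ginzburg-Landau models, arXiv:2605.11834.
\bibitem{CGZ} A. Cosenza, M. Goldman and A. Zilio, A $\Gamma$-convergence result for 2D type-I superconductors, arXiv:2504.19587.
\bibitem{DGR} G. De Philippis, M. Goldman and B. Ruffini, From energy bounds to dimensional estimates in a branched transport model for type-I superconductors, arXiv:2304.12715.
\bibitem{FdL} C. Fefferman and R. de la Llave, Relativistic stability of matter I, \emph{Rev. Mat. Iberoamericana} 2 (1986), 119--213.
\bibitem{Feller} W. Feller, \emph{An Introduction to Probability Theory and Its Applications}, Vol.~II, 2nd ed., Wiley, 1971.
\bibitem{FMP} N. Fusco, F. Maggi and A. Pratelli, The sharp quantitative isoperimetric inequality, \emph{Ann. of Math.} 168 (2008), 941--980.
\bibitem{Gol} M. Goldman, Self-similar minimizers of a branched transport functional, \emph{Indiana Univ. Math. J.} 69 (2020), 1073--1104.
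\bibitem{KnMu} H. Kn\"upfer and C.~B. Muratov, Domain structure of bulk ferromagnetic crystals in applied fields near saturation, \emph{J. Nonlinear Sci.} 21 (2011), 921--962.
\bibitem{KnSt} H. Kn\"upfer and D. Stantejsky, Asymptotic shape of isolated magnetic domains, arXiv:2201.02384.
\bibitem{KM} R.~V. Kohn and S. M\"uller, Surface energy and microstructure in coherent phase transitions, \emph{Comm. Pure Appl. Math.} 47 (1994), 405--435.
\bibitem{Landau} L.~D. Landau, On the theory of the intermediate state of superconductors, \emph{J. Phys. USSR} 7 (1943), 99--107.
\bibitem{LY} Y. Lei and J. Yang, Magnetic flux branching in type-I superconductors: sharp scaling laws in a half-space model, arXiv:2612.49965.
\bibitem{MM} L. Modica and S. Mortola, Un esempio di $\Gamma^-$-convergenza, \emph{Boll. Un. Mat. Ital. B} 14 (1977), 285--299.
\bibitem{Rudin} W. Rudin, \emph{Functional Analysis}, 2nd ed., McGraw-Hill, 1991.
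\bibitem{VW} A.~W. van der Vaart and J.~A. Wellner, \emph{Weak Convergence and Empirical Processes}, Springer, 1996.
\end{thebibliography}

\end{document}
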